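\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\mass}{\mathbf{M}}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\ip}[2]{\langle\nabla #1,\nabla #2\rangle}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Mean curvature flow in CAT(0)-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a mean curvature flow, in the sense of Brakke, starting from any compactly supported integral cycle in any proper CAT(0)-space. The dimension and codimension are arbitrary, and the space may be infinite dimensional and nowhere a manifold. Almost every time slice is integer rectifiable, Huisken's monotonicity formula holds, and near each point of Gaussian density close to one the time slices are bi-H\"older manifolds. In a compact space with curvature bounded above, the flow exists for all time and subconverges to a stationary integral measure, which is nonzero if the initial cycle is homologically nontrivial. The main ingredient is an extension of Allard's compactness theorem to CAT(0)-spaces.
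\end{abstract}
\maketitle

\section{Introduction}

In 1964, Eells and Sampson \cite{ES} produced harmonic maps into non-positively curved manifolds by following the gradient flow of the Dirichlet energy. The gradient flow of area, which is the mean curvature flow, develops singularities even in Euclidean space. Brakke \cite{Br} built a weak theory for it on Allard's varifolds \cite{Al72}, and proved existence and partial regularity. Huisken's monotonicity formula \cite{Hu}, Ilmanen's elliptic regularization \cite{Il} and White's local regularity theorem \cite{Wh05} have since become the basic tools of the subject.

For the Dirichlet energy, the theory has been carried over to singular spaces. Gromov--Schoen \cite{GS} and Korevaar--Schoen \cite{KS} treated harmonic maps into CAT(0)-spaces, and Mayer \cite{Ma} constructed their heat flow. Recently Lin, Segatti, Sire and Wang \cite{LSSW} obtained this flow by an elliptic regularization of Ilmanen's type. Its Lipschitz regularity was established in \cite{LSSW}, by Zhang--Zhu \cite{ZZ}, by Lin--Wang \cite{LW}, and for RCD domains by Han--Zhang--Zhu \cite{HZZ}. The paper \cite{LW}, which is the starting point of the present work, shows how much follows from a one-sided variational inequality and deformations along geodesics.

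For the area, the theory in CAT(0)-spaces has so far been stationary. It includes the integral currents of Ambrosio--Kirchheim \cite{AK1}, the minimizing fillings of Wenger \cite{We05}, the structure of minimal discs by Stadler \cite{St}, and the sharp filling inequality of OpenAI \cite{OAI}, streamlined and extended by Lytchak \cite{Ly}. Birkhoff's discrete shortening of curves is available \cite{Li}, and Allard's regularity theorem is known under two-sided curvature bounds \cite{ACDN}, where the space is a manifold. To our knowledge, neither a mean curvature flow nor a compactness theorem for varifolds was available in general CAT(0)-spaces. Area is not convex, so the theory of convex gradient flows does not apply. There is also no Grassmann bundle on which to define varifolds, and deformations can be run in one direction only.

In this paper, we construct the flow and prove its partial regularity. We first fix the setting. Throughout, $(X,d)$ is a proper CAT(0)-space, that is, one whose closed balls are compact, and $k\ge1$. For $p\in X$ put
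\[
d_p=d(p,\cdot),\qquad f_p=\tfrac12 d_p^2 .
\]
Let $\A=\A(X)$ be the algebra of functions $\Phi(f_{p_1},\dots,f_{p_N})$ with $\Phi$ smooth, and let $\A_c(U)$ consist of those with compact support in $U$. A Radon measure is {\it $k$-integral} if it equals $\theta\,\HH^k\res S$, where $S$ is countably $\HH^k$-rectifiable and $\theta$ is integer valued. Such a measure determines the product $\ip\phi\psi$ of the {\it tangential} gradients of Lipschitz functions (see Section 2.1). Currents are understood in the sense of \cite{AK1}, or locally in the sense of \cite{La}. Following White \cite{Wh09}, an integer rectifiable current $P$ is {\it compatible} with $\mu$ if $\mu-\|P\|$ is twice an integral measure.

\begin{definition}\label{def}
Let $(\mu_t)_{t\ge0}$ be Radon measures supported in a common compact subset of $X$, with $\mu_t$ $k$-integral for a.e. $t$, and let $\mu=\mu_t\,dt$. This family is an {\it integral Brakke flow} if there are $0\le v\in L^2(\mu)$ and a linear map $H:\A\to L^2(\mu)$, obeying the chain rule, with the following properties. If $\phi\in\A$ is $L$-Lipschitz on an open set $U$, then
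\begin{equation}\label{normal}
(H\phi)^2\le v^2\big(L^2-|\nabla\phi|^2\big)\qquad\mu\text{-a.e. in }U\times(0,\infty).
\end{equation}
For all $p\in X$, all $0\le t_1<t_2$, and all $\phi=\Phi(t,f_{p_1},\dots,f_{p_N})\ge0$ with $\Phi$ smooth on $[t_1,t_2]\times\R^N$,
\begin{align}
&\int_{t_1}^{t_2}\!\!\int \big(\phi\,(k+Hf_p)+\ip\phi{f_p}\big)\,d\mu_tdt\le0,\label{radial}\\
&\int\phi\,d\mu_{t_2}-\int\phi\,d\mu_{t_1}\le\int_{t_1}^{t_2}\!\!\int\big(\partial_t\phi+H\phi-v^2\phi\big)\,d\mu_tdt .\label{brakke}
\end{align}
\end{definition}

By \eqref{normal}, $H$ is a normal velocity of length at most $v$. Inequality \eqref{radial} reads $(\Delta-H)f_p\ge k$. It says that $H$ is the mean curvature, much as the evolution variational inequality in \cite{LW} expresses the heat equation. Finally \eqref{brakke} is Brakke's inequality. In a Hadamard manifold, Definition \ref{def} is equivalent to the usual one, see Remark \ref{smooth}.

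We write $\M$ for the support of $\mu$ in $X\times(0,\infty)$, and $M_t=\{x:(x,t)\in\M\}$. Let $T$ be an integral $(k+1)$-current in $X\times[0,\infty)$ with $\partial T=T_0\times\{0\}$. Its slices are $T_t=\pi_\#\partial\big(T\res X\times(t,\infty)\big)$, where $\pi$ is the projection to $X$. The flow {\it carries} $T$ if $\spt T\cap\{t>0\}\subset\M$ and $T_t$ is compatible with $\mu_t$ for a.e. $t$. In particular, such a flow cannot vanish while $T_t\neq0$.

\begin{theorem}[Existence]\label{exist}
Let $T_0$ be a compactly supported integral $k$-cycle in a proper CAT(0)-space $X$. There is an integral Brakke flow with $\mu_0=\|T_0\|$ that carries a current $T$ with $\partial T=T_0\times\{0\}$. Moreover:
\begin{itemize}
\item[(i)] $\mu_t\rightharpoonup\|T_0\|$ as $t\to0$, and $T_s-T_t$ bounds a current of mass at most $\mass(T_0)|t-s|^{1/2}$;
\item[(ii)] if $\spt T_0\subset\overline B_R(p)$, then $\spt\mu_t\subset\{d_p^2\le R^2-2kt\}$.
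\end{itemize}
\end{theorem}

For $a>0$ define
\[
\rho_{p,a}=(4\pi a)^{-k/2}e^{-d_p^2/4a},\qquad F(p,a,t)=\int\rho_{p,a}\,d\mu_t .
\]

\begin{theorem}[Monotonicity and regularity]\label{reg}
For every integral Brakke flow, $F(p,s-t,t)$ is non-increasing in $t\in[0,s)$. Its limit $\Theta(p,s)$ as $t\uparrow s$ is upper semi-continuous, is at least $1$ on $\M$, and equals the multiplicity $\mu$-a.e.

For $0<\eta<1$ there is $\delta=\delta(k,\eta)>0$ with the following property. Suppose that the flow carries a current, that $(x_0,t_0)\in\M$, and that $\Theta(x_0,t_0)<1+\delta$. Then there is $r_0>0$ such that, for every $(x,t)\in\M$ with $d(x,x_0)<r_0$, $|t-t_0|<r_0^2$ and every $r\le r_0$, some Lipschitz map $h:X\to\R^k$ with $h(x)=0$ satisfies
\begin{align}
&\big||h(y)-h(y')|-d(y,y')\big|\le\eta r\quad\text{for }y,y'\in B_{2r}(x)\cap\textstyle\bigcup_{|s-t|\le r^2}M_s,\label{flat1}\\
&h\big(M_s\cap B_{2r}(x)\big)\supset B_r(0)\quad\text{for }|s-t|\le r^2.\label{flat2}
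\end{align}
In particular, if $0<\alpha<1$ and $\eta\le\eta(k,\alpha)$, then near $(x_0,t_0)$ every slice $M_t$ is a topological $k$-manifold, with charts that are $\alpha$-H\"older continuous together with their inverses.
\end{theorem}

Thus almost every point of multiplicity one is regular. This is the counterpart of Brakke's regularity theorem, and $\delta$ does not depend on $X$. Also, if $F(p,a,0)<1+\delta$ for all $p$ and all $a\le a_0$, then every point of $M_t$ is regular for $0<t\le a_0$.

Next let $\Sigma$ be a compact length space that is locally CAT($\kappa$) for some $\kappa\in\R$. After scaling, $\Sigma$ is CAT(1), and it is the unit sphere of its Euclidean cone, which is a proper CAT(0)-space \cite[II.3.14, II.4.16]{BH}. We call $(\hat\mu_s)_{s\ge0}$ a Brakke flow in $\Sigma$ if there is an integral Brakke flow $(\mu_t)$ in the cone such that $\mu_t$ lies on the sphere of radius $r=\sqrt{1-2kt}=e^{-ks}$, and $\hat\mu_s$ is the radial projection of $r^{-k}\mu_t$. For smooth $\Sigma$, this is the classical correspondence between the two flows. The next result is an analogue for area of the theorem of Eells and Sampson.

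\begin{theorem}[Long time behavior]\label{long}
Every integral $k$-cycle $T_0$ in $\Sigma$ generates a Brakke flow $(\hat\mu_s)_{s\ge0}$ in $\Sigma$, with $\hat\mu_0=\|T_0\|$ and non-increasing mass. Along a sequence $s_j\to\infty$ it converges to a $k$-integral measure $\mu_\infty$ that is stationary, in the sense that
\begin{equation}\label{stationary}
\int\ip\phi{\ell_p}\,d\mu_\infty\ge k\int\phi\,\ell_p\,d\mu_\infty,\qquad \ell_p=\cos\min\{d_\Sigma(p,\cdot),\pi\},
\end{equation}
for all $p\in\Sigma$ and $0\le\phi\in\A$. The measure $\mu_\infty$ is compatible with an integral cycle homologous to $T_0$. In particular, $\mu_\infty\ne0$ if $T_0$ is not a boundary.
\end{theorem}

These results rest on the following version of Allard's compactness theorem. An $m$-integral measure $\mu$ on an open subset $U$ of a proper CAT(0)-space $Y$ has {\it first variation bounded by} a Radon measure $\sigma$ if
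\begin{equation}\label{FV}
\int\big(m\phi+\ip\phi{f_p}\big)\,d\mu\le\int\phi\,d_p\,d\sigma\qquad\text{for all }p\in Y,\ 0\le\phi\in\A_c(U).
\end{equation}

\begin{theorem}[Compactness]\label{allard}
Let $\mu_j$ be $m$-integral measures on $U$ with first variation bounded by $\sigma_j$, and let $\sup_j(\mu_j+\sigma_j)(U)<\infty$. Along a subsequence, $\mu_j\rightharpoonup\mu$ and $\sigma_j\rightharpoonup\sigma$, where $\mu$ is $m$-integral with first variation bounded by $\sigma$, and
\begin{equation}\label{varconv}
\ip\phi\psi\,\mu_j\rightharpoonup\ip\phi\psi\,\mu\qquad\text{for all }\phi,\psi\in\A .
\end{equation}
If $P_j$ are integer rectifiable currents in $U$, without boundary in $U$ and compatible with $\mu_j$, then a subsequence converges to a current compatible with $\mu$.
\end{theorem}

Several ideas are taken from earlier work. An inequality of the form \eqref{FV}, obtained from geodesic contractions and read as a mean curvature bound, is used for extremal cycles in \cite{OAI,Ly}. The approximation scheme and its energy identity are Ilmanen's \cite{Il}, and in Euclidean space the compatibility statement is White's \cite{Wh09}. The expansion of Gaussian moments in Lemma \ref{flat} follows an idea of Preiss \cite{Pr}. Lemma \ref{constancy} adapts Allard's constancy lemma \cite{Al86}, see also \cite{DDG}.

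The new point is that the ambient space is never differentiated. We show that a measure which satisfies \eqref{FV} with small error, and has almost constant density ratios, supplies its own coordinates. These are the functions $f_x-f_p$ with $x,p$ in its support. They are almost harmonic and almost orthonormal, and they replace the orthogonal projection onto a tangent plane.

We make no claim of uniqueness, which fails for Brakke flows already in Euclidean space. We do not treat non-proper spaces or regularity at higher multiplicity, and we do not know whether the charts in Theorem \ref{reg} can be taken bi-Lipschitz.

\section{Compactness of integral measures}

\subsection{Preliminaries}
We use two consequences of the CAT(0) condition. Let $x',y'$ lie on the geodesics from $p$ to $x,y$, with $d_p(x')=\alpha d_p(x)$ and $d_p(y')=\beta d_p(y)$. Triangle comparison gives
\begin{equation}\label{comparison}
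d^2(x',y')\le\alpha\beta\,d^2(x,y)+(\alpha-\beta)\big(\alpha d_p^2(x)-\beta d_p^2(y)\big).
\end{equation}
Reshetnyak's quadrilateral comparison \cite[Corollary 2.1.3]{KS} gives
\begin{equation}\label{quad}
\mathrm{Lip}(f_p-f_q)\le d(p,q).
\end{equation}

The following facts are from \cite{Ki,AK2} and \cite[Section 9]{AK1}; see \cite[Section 2]{Ly} for the CAT(0) case. A countably $\HH^m$-rectifiable set is covered, up to a null set, by bi-Lipschitz charts $\varphi$ defined on compact subsets of $\R^m$. In a CAT(0)-space the metric differential of $\varphi$ is a.e. given by an inner product $g$, and $\HH^m=\sqrt{\det g}\,dy$ in the chart. The quantity
\[
\ip\phi\psi=g^{ab}\,\partial_a(\phi\circ\varphi)\,\partial_b(\psi\circ\varphi)
\]
is independent of the chart, and the area and coarea formulas hold. A measure $\mu=\theta\HH^m\res S$ has density $\lim_{r\to0}\mu(B_r(x))/\omega_mr^m=\theta(x)$ a.e. The mass measure of an integer rectifiable current is an integral measure, and its slices inherit its multiplicity.

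A {\it weak varifold} in $U\subset Y$ is a pair $(\mu,\Gamma)$. Here $\mu$ is a Radon measure on $U$, and $\Gamma:\A\times\A\to L^\infty_{\rm loc}(\mu)$ is symmetric, bilinear and obeys the chain rule. We require $0\le\Gamma(\phi):=\Gamma(\phi,\phi)\le L^2$ a.e. on every open set where $\phi$ is $L$-Lipschitz. In particular $\Gamma(f_p)\le d_p^2$.

Suppose that \eqref{FV} holds with $\Gamma$ in place of $\ip\cdot\cdot$. Define $\Delta\psi(\phi)=-\int\Gamma(\phi,\psi)\,d\mu$ for $\phi\in\A_c(U)$. Then $\Delta f_p-m\mu+d_p\sigma$ is a nonnegative functional, so $\Delta f_p$ is a Radon measure. By the chain rule, so is
\[
\Delta\Phi(f_{p_1},\dots,f_{p_N})=\sum\partial_i\Phi\,\Delta f_{p_i}+\sum\partial_{il}\Phi\,\Gamma(f_{p_i},f_{p_l})\,\mu .
\]

Call a point $p$ with $B_{5R}(p)\Subset U$ {\it $(\Lambda,R)$-good} if $\sigma(B_r(p))\le\Lambda\mu(B_{5r}(p))$ for all $r\le R$, and {\it bad} otherwise. By the $5r$-covering lemma,
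\begin{equation}\label{maximal}
\mu(\{\text{bad points of }E\})\le\Lambda^{-1}\sigma(B_R(E)).
\end{equation}

\begin{lemma}\label{density}
Let $p$ be $(\Lambda,R)$-good and $\psi(r)=r^{-m}\mu(B_r(p))$. For $0<s<r\le R$,
\begin{equation}\label{almostmono}
\psi(s)\le\psi(r)+5^m\Lambda r\,e^{5^m\Lambda R}R^{-m}\mu(B_{5R}(p)).
\end{equation}
In particular, $\mu$ has a finite $m$-density at $p$.
\end{lemma}

\begin{proof}
Take $\phi=g(d_p/r)$, where $g$ is smooth, non-increasing, equal to $1$ near $0$ and supported in $[0,1)$. Since $\Gamma(f_p)\le d_p^2$, we have $\Gamma(\phi,f_p)\ge-r\partial_r\phi$. Hence \eqref{FV} gives $\partial_r\big(r^{-m}\int\phi\,d\mu\big)\ge-r^{-m}\sigma(B_r(p))$. Integrating and letting $g\uparrow1_{[0,1)}$, we obtain
\[
\psi(s)\le\psi(r)+5^m\Lambda\int_s^r\psi(5u)\,du .
\]
Apply Gronwall's lemma to $\sup_{[s,5R]}\psi$, using this inequality with $r=R$. It gives $\psi\le e^{5^m\Lambda R}R^{-m}\mu(B_{5R}(p))$ on $(0,5R]$, and \eqref{almostmono} follows.
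\end{proof}

\subsection{Almost uniform measures are almost flat}

\begin{lemma}\label{flat}
Let $(\mu_j,\Gamma_j)$ be weak varifolds in balls $B_{R_j}(x_j)$ of proper CAT(0)-spaces $Y_j$, with $R_j\to\infty$ and first variation bounded by $\sigma_j$. Write $B_R=B_R(x_j)$. Let $\theta>0$, and let $G_j\ni x_j$ be Borel sets such that, for all $r,R>0$,
\begin{equation}\label{uniform}
\sigma_j(B_R)+\mu_j(B_R\setminus G_j)+\sup_{p\in G_j\cap B_R}\big|\mu_j(B_r(p))-\theta\omega_mr^m\big|\to0 .
\end{equation}
Along a subsequence there are $p^1_j,\dots,p_j^m\in G_j$ with $d(x_j,p_j^a)\to1$ and $d(p_j^a,p_j^b)\to\sqrt2$ for $a\ne b$. For any such points, define $h_j:Y_j\to\R^m$ by $h_j^a=f_{x_j}-f_{p_j^a}+f_{x_j}(p_j^a)$. These maps are uniformly Lipschitz, and along a subsequence the following hold for every $R$.
\begin{itemize}
\item[(i)] $|h_j(p)-h_j(q)|-d(p,q)\to0$ uniformly for $p,q\in G_j\cap B_R$, and $(h_j)_\#(\mu_j\res B_R)\rightharpoonup\theta\LL^m\res B_R(0)$.
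\item[(ii)] $|\Delta h_j^a|(B_R)\to0$ and $\int_{B_R}|\Gamma_j(h_j^a,h_j^b)-\delta_{ab}|\,d\mu_j\to0$.
\item[(iii)] Let $w_j\in\A(Y_j)$ and $w_j(x_j)=0$. Suppose there is $L$ such that, for each $R$, $w_j$ is eventually $L$-Lipschitz on $B_R$ and $|\Delta w_j|(B_R)\to0$. Along a further subsequence there is $\xi\in\R^m$ such that $w_j-\xi\cdot h_j\to0$ uniformly on $G_j\cap B_R$ and $\int_{B_R}\Gamma_j(w_j-\xi\cdot h_j)\,d\mu_j\to0$.
\end{itemize}
\end{lemma}

\begin{proof}
{\it Step 1.} Let $p=p_j\in G_j$ stay at bounded distance from $x_j$, and put $\lambda_j=\Delta f_p-m\mu_j+d_p\sigma_j\ge0$. For non-increasing $g\in C_c^\infty([0,\infty))$,
\[
\int g(f_p)\,d\lambda_j+\int|g'(f_p)|\big(d_p^2-\Gamma_j(f_p)\big)d\mu_j=-\int\big(2f_pg'(f_p)+mg(f_p)\big)d\mu_j+o(1).
\]
By \eqref{uniform}, the right side tends to $-\theta\int_{\R^m}\mathrm{div}\big(g(|y|^2/2)y\big)dy=0$. Both terms on the left are nonnegative. Hence
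\begin{equation}\label{equality}
|\Delta f_{p_j}-m\mu_j|(B_R)\to0,\qquad\int_{B_R}\big|\Gamma_j(f_{p_j})-d_{p_j}^2\big|\,d\mu_j\to0 .
\end{equation}
Consequently, for every $g\in C_c^\infty([0,\infty))$, we have in total variation
\begin{equation}\label{radialLap}
\Delta g(f_{p_j})-(Dg)(f_{p_j})\,\mu_j\to0,\qquad Dg(u):=2ug''(u)+mg'(u).
\end{equation}

{\it Step 2.} By \eqref{uniform} and Gromov's compactness theorem, a subsequence of $(G_j,x_j,\mu_j\res G_j)$ converges, in the pointed measured Gromov--Hausdorff sense, to a proper space $(Z,x,\nu)$. It satisfies $\nu(B_r(p))=\theta\omega_mr^m$ for all $p\in Z$ and $r>0$. We claim that $Z=\R^m$.

Pass to the limit in the identity $\int f_p\,d\Delta g(f_q)=\int g(f_q)\,d\Delta f_p$, using \eqref{equality} and \eqref{radialLap}. This gives
\[
\int f_p\,(Dg)(f_q)\,d\nu=m\int g(f_q)\,d\nu\qquad(p,q\in Z).
\]
Since $\nu$ has polynomial growth, the identity extends to $g_t(u)=\theta^{-1}(4\pi t)^{-m/2}e^{-u/2t}$, which satisfies $\partial_tg_t=Dg_t$. The probability measures $\nu_{q,t}=g_t(f_q)\nu$ tend to the Dirac mass at $q$ as $t\to0$. Therefore
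\begin{equation}\label{mean}
\int f_p\,d\nu_{q,t}=f_p(q)+mt .
\end{equation}
Put $\langle p,q\rangle=f_x(p)+f_x(q)-f_p(q)$, so that $|\langle p,q\rangle|\le d_x(p)d_x(q)$. By \eqref{mean},
\[
\langle p,q\rangle=\int\langle p,y\rangle\,d\nu_{q,t}(y)=\int\langle p,y\rangle\exp\Big(\frac{\langle q,y\rangle-f_x(q)}{2t}\Big)d\nu_{x,t}(y).
\]
Expand the exponential to first order as $t\to\infty$. The constant terms contribute nothing, because $\int\langle p,y\rangle\,d\nu_{x,t}=\langle p,x\rangle=0$. The remainder contributes $O(t^{-1/2})$. Thus
\begin{equation}\label{cov}
\langle p,q\rangle=\lim_{t\to\infty}\frac1{2t}\int\langle p,y\rangle\langle q,y\rangle\,d\nu_{x,t}(y).
\end{equation}
So the kernel $\langle\cdot,\cdot\rangle$ is positive semi-definite. Hence $Z$ embeds isometrically in a Hilbert space, with $x=0$ and with this kernel as inner product. For orthonormal $e_1,\dots,e_n$ in the span of $Z$, \eqref{cov} and \eqref{mean} give
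\[
n=\lim_{t\to\infty}\frac1{2t}\int\sum_a\langle e_a,y\rangle^2d\nu_{x,t}\le\frac1{2t}\int|y|^2d\nu_{x,t}=m .
\]
Thus $Z$ is a closed subset of $\R^m$. Differentiation of measures gives $\nu=\theta\LL^m\res Z$. Since $\nu(B_r(0))=\theta\omega_mr^m$ for all $r$, we conclude that $Z=\R^m$.

Admissible points $p_j^a$ therefore exist, and any such points subconverge to an orthonormal basis. Then $h_j$ converges to the corresponding coordinates, which is (i). The Lipschitz bound is \eqref{quad}, and the first part of (ii) follows from \eqref{equality}.

{\it Step 3.} Suppose that $w_j\in\A(Y_j)$ are uniformly Lipschitz on each $B_R$, that $w_j\to0$ uniformly on each $G_j\cap B_R$, and that $|\Delta w_j|(B_R)\to0$. For a cutoff $\chi=g(f_{x_j})$,
\begin{equation}\label{strong}
\int\chi\,\Gamma_j(w_j)\,d\mu_j=-\int w_j\Gamma_j(\chi,w_j)\,d\mu_j-\int\chi w_j\,d\Delta w_j\to0 .
\end{equation}
Given $p\in\R^m$, take $p_j\in G_j$ converging to $p$, and apply this to $w_j=f_{p_j}-f_{x_j}+p\cdot h_j-|p|^2/2$. Together with \eqref{equality}, it shows that $\Gamma_j(f_{x_j}-p\cdot h_j)-|h_j-p|^2\to0$ in $L^1(B_R,\mu_j)$. Add these relations for $p$ and $-p$, and subtract twice the one for $p=0$. We get $\Gamma_j(p\cdot h_j)\to|p|^2$ in $L^1$, and (ii) follows by polarization.

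In (iii), a subsequence of $w_j|_{G_j}$ converges to an $L$-Lipschitz function $w$ on $\R^m$. By \eqref{radialLap} and the identity $\int w_j\,d\Delta g(f_q)=\int g(f_q)\,d\Delta w_j$, every radial mollification of $w$ is harmonic. By Liouville's theorem, $w(y)=\xi\cdot y$. Now apply \eqref{strong} to $w_j-\xi\cdot h_j$.
\end{proof}

Let $\B$ be the open unit ball of $\R^m$. Let $\chi_j\in[0,1]$ be a fixed smooth function of $f_{x_j}$, equal to $1$ on $B_2$ and to $0$ outside $B_3$.

\begin{lemma}\label{constancy}
In Lemma \ref{flat}, suppose that $\mu_j=\theta_j\HH^m\res S_j$ is integral and that $\Gamma_j=\ip\cdot\cdot$. Then $\theta$ is an integer, and
\[
N_j(y):=\sum_{x\in S_j\cap h_j^{-1}(y)}\chi_j(x)\theta_j(x)\to\theta\quad\text{in measure on }\B .
\]
Let $P_j$ be integer rectifiable currents with $\|P_j\|\le\mu_j$ and no boundary in $B_4$. Let $u_j\in L^1(\R^m)$ represent $(h_j)_\#(P_j\res\chi_j)$. Along a subsequence, $u_j$ converges in $L^1(\B)$ to an integer constant $n$. If $P_j$ is compatible with $\mu_j$, then $n\equiv\theta$ mod $2$.
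\end{lemma}

\begin{proof}
By (i), the set $D_j=\{2\le d_{x_j}\le3,\ |h_j|\le1\}$ has $\mu_j(D_j)\to0$. Hence $\LL^m(h_j(D_j\cap S_j))\to0$, and $N_j$ is integer valued on the rest of $\B$. By the area formula, $N_j\LL^m=(h_j)_\#(\chi_jJ_j\mu_j)$, where $J_j^2=\det\ip{h_j^a}{h_j^b}$. So $N_j\rightharpoonup\theta$ in $\B$, by (i) and (ii). For $g\in C_c^\infty(\B)$,
\[
\sum_b\int\chi_j\,\partial_bg(h_j)\ip{h^b_j}{h^a_j}d\mu_j=-\int\chi_jg(h_j)\,d\Delta h_j^a-\int g(h_j)\ip{\chi_j}{h_j^a}d\mu_j .
\]
With (ii), this gives $|\int N_j\partial_ag|\le o(1)\|\nabla g\|_\infty$. Thus $\nabla N_j=\mathrm{div}E_j$ in $\B$, for matrix valued measures with $|E_j|(\B)\to0$.

For $\zeta\in C_c^\infty(\B)$ we have $\nabla(\zeta N_j)=\mathrm{div}(\zeta E_j)+b_j$, where the measures $b_j$ have bounded mass. Mollify at a scale so small that $\zeta N_j$ changes by $o(1)$ in $L^1$. With $K(y)=y/(m\omega_m|y|^m)$,
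\[
\zeta N_j=K*\mathrm{div}(\zeta E_j)+K*b_j .
\]
The first term tends to $0$ in distributions. It also tends to $0$ in measure, by the weak $(1,1)$ estimate for singular integrals. The second term is precompact in $L^1_{\rm loc}$, and its limit must therefore be $\zeta\theta$. So $N_j\to\theta$ in measure, and $\theta$ is an integer.

Next, $|Du_j|(\B)\le C\mu_j(D_j)\to0$, because $\partial(P_j\res\chi_j)=-P_j\res d\chi_j$. By Poincar\'e's inequality, $u_j$ subconverges in $L^1(\B)$ to a constant $n$. For a.e. $y$,
\begin{equation}\label{degree}
u_j(y)=\sum_{x\in S_j\cap h_j^{-1}(y)}\pm\chi_j(x)\vartheta_j(x),
\end{equation}
where $\vartheta_j$ is the multiplicity of $P_j$. Outside $h_j(D_j\cap S_j)$ this is an integer, which in the compatible case is congruent to $N_j(y)$ mod $2$.
\end{proof}

\subsection{Rectifiability, integrality and compatibility}\ 

\medskip
\noindent{\bf Proof of Theorem \ref{allard}}: Fix a countable dense set $\mathcal C\subset Y$. Pass to a subsequence such that $\mu_j$, $\sigma_j$ and all $\ip{f_p}{f_q}\mu_j$ with $p,q\in\mathcal C$ converge. By \eqref{quad} and the chain rule, $\ip\phi\psi\mu_j\rightharpoonup\Gamma(\phi,\psi)\mu$ for all $\phi,\psi\in\A$. Here $(\mu,\Gamma)$ is a weak varifold with first variation bounded by $\sigma$.

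{\it Step 1: density.} By \eqref{maximal} and Lemma \ref{density}, $\mu$ has a finite density $\theta$ at $\mu$-a.e. point. To see that $\theta\ge1$, fix $U'\Subset U$, a small $R$, and $\Lambda$. By \eqref{almostmono}, there is $C$ independent of $j$ such that $\mu_j$-a.e. point $q\in U'$ that is good for $(\mu_j,\sigma_j)$ satisfies
\[
\mu_j(B_r(q))\ge(\omega_m-Cr)r^m\qquad(r\le R).
\]
Let $E$ be the set of $p\in U'$ with $\mu(\overline B_r(p))<(\omega_m-Cr)r^m$ for some $r\le R$. Each $p\in E$ has a neighborhood in which, for large $j$, $\mu_j$-a.e. point is bad. Covering compact subsets of $E$ by finitely many such neighborhoods, we obtain $\mu(E)\le\Lambda^{-1}\sup_j\sigma_j(U)$ from \eqref{maximal}. Letting $\Lambda\to\infty$ gives $\theta\ge1$ a.e.

In particular $\limsup_{r\to0}\mu(B_{2r})/\mu(B_r)<\infty$ a.e., so the Lebesgue differentiation theorem holds for $\mu$ \cite[Section 3.4]{HKST}.

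{\it Step 2: blow-up.} By the theorems of Egorov and Lusin, $\mu$ is concentrated on countably many compact sets $G$ on which $\theta$ is continuous and the density ratios converge uniformly. Almost every $x\in G$ is a density point of $G$ and a Lebesgue point of all $\Gamma(f_p,f_q)$, $p,q\in\mathcal C$. By the covering argument behind \eqref{maximal}, almost every $x$ also satisfies $(\sigma+|\Delta f_p|)(B_r(x))=O(r^m)$ for all $p\in\mathcal C$.

Fix such a point $x$, and let $r_i\to0$. Replace $d,\mu,\Gamma,\sigma$ by $d/r_i$, $r_i^{-m}\mu$, $r_i^2\Gamma$, $r_i^{1-m}\sigma$. Then \eqref{uniform} holds with $G_i=G$ and $\theta=\theta(x)$. Lemma \ref{flat}(iii) applies to $w_i=(f_p-f_p(x))/r_i$ for each $p\in\mathcal C$. Along a subsequence we obtain vectors $\xi_p\in\R^m$, and by (ii) and (iii),
\begin{equation}\label{gram}
\xi_p\cdot\xi_q=\Gamma(f_p,f_q)(x).
\end{equation}

{\it Step 3: rectifiability.} Let $S^*$ be the set where the matrix $(\Gamma(f_p,f_q))_{p,q\in\mathcal C}$ has rank at least $m$. In the definition of $h_i$, replace $x$ and $p_i^a$ by sufficiently close points of $\mathcal C$. By \eqref{quad} and (ii), $\mu(B_{r_i}(x)\setminus S^*)=o(r_i^m)$. Since this holds at a.e. $x$, the density theorem gives $\mu(U\setminus S^*)=0$.

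So for a.e. $x\in G$ we may choose $q_1,\dots,q_m\in\mathcal C$ such that $\gamma_{ab}=\Gamma(f_{q_a},f_{q_b})(x)$ is invertible. Let $\gamma^{ab}$ be its inverse, and let $\Phi=(f_{q_1},\dots,f_{q_m})$. We claim that, as $y\to x$ within $G$ and for each $p\in\mathcal C$,
\begin{align}
d^2(x,y)&=\gamma^{ab}\big(\Phi_a(y)-\Phi_a(x)\big)\big(\Phi_b(y)-\Phi_b(x)\big)+o(d^2(x,y)),\label{md}\\
f_p(y)-f_p(x)&=\gamma^{ab}\,\Gamma(f_p,f_{q_a})(x)\big(\Phi_b(y)-\Phi_b(x)\big)+o(d(x,y)).\label{diff}
\end{align}
Indeed, given $y_i\to x$ in $G$, use Step 2 with $r_i=d(x,y_i)$. Along a subsequence, $h_i(y_i)$ tends to a unit vector $e$, and $(f_p(y_i)-f_p(x))/r_i\to\xi_p\cdot e$. By \eqref{gram}, the $\xi_{q_a}$ form a basis with Gram matrix $\gamma$. Both formulas follow by expanding $e$ in this basis.

By \eqref{md}, $\mu$ is concentrated on a countable union $S$ of compact sets, on each of which one of the countably many maps $\Phi$ is bi-Lipschitz. Since the density of $\mu$ is positive and finite, $\mu=\theta\HH^m\res S$. In the chart $\Phi^{-1}$, \eqref{md} says that the metric differential is $\gamma^{-1}$. Then \eqref{diff} and \eqref{gram} give
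\[
\ip{f_p}{f_q}=\gamma^{ab}\,\Gamma(f_p,f_{q_a})\Gamma(f_q,f_{q_b})=\Gamma(f_p,f_q)\quad\text{a.e.}
\]
This proves \eqref{varconv}, and hence \eqref{FV} for $\mu$.

{\it Step 4: integrality.} Return to Step 2. Let $G_i'$ be the open $r_i/i$-neighborhood of $G$. If $j(i)\to\infty$ fast enough, weak convergence shows that the rescalings of $(\mu_{j(i)},\sigma_{j(i)})$ also satisfy \eqref{uniform}, with the sets $G'_i$ and the constant $\theta(x)$. By Lemma \ref{constancy}, $\theta(x)$ is an integer.

{\it Step 5: compatibility.} By the compactness theorem for locally integral currents \cite{AK1,La}, a subsequence of $P_j$ converges to an integer rectifiable current $P$ without boundary in $U$, and $\|P\|=\vartheta\HH^m\res S\le\mu$. Let $x$ be, in addition, a density point of $\{\theta=\theta(x),\ \vartheta=\vartheta(x)\}$.

Apply Lemma \ref{constancy} to the rescalings of $(\mu,P)$ and to those of $(\mu_{j(i)},P_{j(i)})$, using the same maps $h_i$. If $j(i)$ grows fast enough, weak convergence shows that both sequences yield the same integer $n$. The second sequence gives $n\equiv\theta(x)$ mod $2$. For the first, outside a subset of $\B$ of measure $o(1)$, all points contributing to $N_i(y)$ have $\chi_i=1$, $\theta=\theta(x)$ and $\vartheta=\vartheta(x)$, while $N_i(y)=\theta(x)$. So exactly one point contributes, and \eqref{degree} gives $|n|=\vartheta(x)$. Hence $\theta-\vartheta$ is a nonnegative even integer a.e. \qed

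\section{Elliptic regularization of the flow}

\subsection{Variations of the minimizer}
Let $A_0=\mass(T_0)$, and let $z$ be the second coordinate on $Y=X\times\R$. Consider integral $(k+1)$-currents $P$ in $X\times[0,\eps^{-2}]$ such that $\partial P-T_0\times\{0\}$ is supported in $\{z=\eps^{-2}\}$. Among them, minimize
\[
\mathcal I_\eps(P)=\frac1\eps\int e^{-z/\eps}\,d\|P\|+e^{-1/\eps^3}\,\mass(\partial P-T_0\times\{0\}).
\]
The cylinder over $T_0$ has value $A_0$. Nearest point projection onto a closed ball $K\supset\spt T_0$ does not increase $\mathcal I_\eps$. Hence the compactness and closure theorems \cite[Theorems 5.2, 8.5]{AK1} give a minimizer $P_\eps$, supported over $K$, with $\mathcal I_\eps(P_\eps)\le A_0$. With gradients taken along $P_\eps$, put
\[
v_\eps=\eps^{-1}\sqrt{1-|\nabla z|^2},\qquad H_\eps\phi=\eps^{-1}\ip\phi z\quad(\phi\in\A(X)).
\]
If $\phi$ is $L$-Lipschitz on $U$, then $\phi+\lambda z/\eps$ is $(L^2+\lambda^2/\eps^2)^{1/2}$-Lipschitz on $U\times\R$. Therefore
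\begin{equation}\label{normaleps}
2\lambda H_\eps\phi\le\lambda^2v_\eps^2+L^2-|\nabla\phi|^2\quad\text{on }U\times\R,\ \text{for all }\lambda\in\R .
\end{equation}
In particular $|H_\eps\phi|\le Lv_\eps$ there, and $|H_\eps f_p|\le d_pv_\eps$.

\begin{lemma}\label{var}
Let $\zeta$ be Lipschitz with compact support in $X\times(0,\eps^{-2})$. Then
\begin{equation}\label{vertical}
\int\ip\zeta z\,d\|P_\eps\|=\eps\int\zeta v_\eps^2\,d\|P_\eps\| .
\end{equation}
If $\zeta\ge0$ and $p\in X$, then
\begin{equation}\label{horizontal}
\int\big(\zeta\,(k+\eps^2v_\eps^2+H_\eps f_p)+\ip\zeta{f_p}\big)\,d\|P_\eps\|\le0 .
\end{equation}
\end{lemma}

\begin{proof}
For a Lipschitz map $\Psi$ with tangential Jacobian $J$, we have $\|\Psi_\#P_\eps\|\le\Psi_\#(J\|P_\eps\|)$. Let $g$ be the metric differential of a chart of $P_\eps$.

Composition with $(x,z)\mapsto(x,z+s\zeta)$ changes $g$ into $g+2s\,d\zeta\,dz+O(s^2)g$. Both signs of $s$ are allowed, so minimality gives $\int e^{-z/\eps}(\ip\zeta z-\zeta/\eps)\,d\|P_\eps\|=0$. Replacing $\zeta$ by $e^{z/\eps}\zeta$ gives \eqref{vertical}.

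Next keep $z$ fixed, and move $x$ towards $p$ by the fraction $s\zeta(x,z)$ of their distance, where $s>0$. By \eqref{comparison}, the new metric differential is at most
\[
g-2s\big[\zeta\,(g-dz^2)+d\zeta\,df_p\big]+O(s^2)g .
\]
Hence $J\le1-s\big[\zeta(k+1-|\nabla z|^2)+\ip\zeta{f_p}\big]+O(s^2)$. By minimality, the integral of the bracket against $e^{-z/\eps}\|P_\eps\|$ is nonpositive. Replacing $\zeta$ by $e^{z/\eps}\zeta$ gives \eqref{horizontal}.
\end{proof}

For $(p,c)\in Y$ we have $f_{(p,c)}=f_p+\frac12(z-c)^2$. Apply \eqref{vertical} to $(z-c)\zeta$ and add \eqref{horizontal}. This gives
\[
\int\big((k+1)\zeta+\ip\zeta{f_{(p,c)}}\big)d\|P_\eps\|\le\int\zeta\big(\eps(z-c)v_\eps^2-H_\eps f_p\big)d\|P_\eps\| .
\]
Since $\eps v_\eps\le1$, it follows that
\begin{equation}\label{FVeps}
\|P_\eps\|\text{ has first variation bounded by }2v_\eps\|P_\eps\|\text{ in }X\times(0,\eps^{-2}).
\end{equation}

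Now put $t=\eps z$, and let $\mu_\eps$ be the image of $\eps\|P_\eps\|$ on $X\times(0,1/\eps)$. Let $\phi(x,t)$ be a test function as in Definition \ref{def}, compactly supported in $0<t<1/\eps$. Letting $\nabla$ and $H_\eps$ act on $\phi$ at fixed $t$, Lemma \ref{var} becomes
\begin{align}
\int\big(|\nabla z|^2\partial_t\phi+H_\eps\phi-v_\eps^2\phi\big)d\mu_\eps&=0,\label{brakkeeps}\\
\int\big(\phi(k+H_\eps f_p)+\ip\phi{f_p}\big)d\mu_\eps&\le-\eps^2\int\big(\phi v_\eps^2+\partial_t\phi\,H_\eps f_p\big)d\mu_\eps .\label{radialeps}
\end{align}
For $\phi\in\A(X)$, let $\nu^\phi_\eps$ be the image of $\phi|\nabla z|^2\mu_\eps$ on the $t$-axis. By \eqref{brakkeeps}, it is a function of bounded variation, with
\begin{equation}\label{BV}
(\nu_\eps^\phi)'=t_\#\big((H_\eps\phi-v_\eps^2\phi)\mu_\eps\big).
\end{equation}
In particular $\nu=\nu^1_\eps$ is non-increasing, and $t_\#\mu_\eps=\nu-\eps^2\nu'$. Hence
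\[
A_0\ge\eps^{-2}\int e^{-t/\eps^2}d\mu_\eps=-\int_{(0,1/\eps)}d\big(e^{-t/\eps^2}\nu\big)\ge(1-e^{-1/\eps^3})\,\nu(0+).
\]
With $A_\eps=A_0/(1-e^{-1/\eps^3})$, we conclude that
\begin{equation}\label{energy}
\nu^1_\eps\le A_\eps,\qquad\int v_\eps^2\,d\mu_\eps\le A_\eps,\qquad\mu_\eps(X\times[s,t])\le A_\eps(t-s+\eps^2).
\end{equation}

\subsection{Passage to the limit}\ 

\medskip
\noindent{\bf Proof of Theorem \ref{exist}}: {\it Step 1: limit measures.} By \eqref{BV}, \eqref{energy} and Helly's theorem, along a sequence $\eps\to0$ we have $\mu_\eps\rightharpoonup\mu=\mu_t\,dt$, with $\mu_t(X)\le A_0$. Moreover, for a.e. $t$ we have $\nu_\eps^\phi(t)\to\int\phi\,d\mu_t$ for all $\phi\in\A$. Using \eqref{quad} and \eqref{normaleps}, we may also assume that
\[
(H_\eps\phi)\mu_\eps\rightharpoonup(H\phi)\mu\quad(\phi\in\A),\qquad v_\eps^2\mu_\eps\rightharpoonup v^2\mu+(\text{a measure singular to }\mu).
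\]
Here $H\phi\in L^2(\mu)$ by \eqref{energy}, and $H$ obeys the chain rule.

{\it Step 2: limit currents.} Let $T_\eps$ be the image of $P_\eps$ under $(x,z)\mapsto(x,\eps z)$. This map has Jacobian at most $\min\{1,\eps(1+v_\eps)\}$, and $\pi$ has Jacobian $\eps v_\eps$. Also $\|P_\eps\|(\{z=0\})\le\eps A_0$. So $\|T_\eps\|\le(1+v_\eps)\mu_\eps$ for $0<t<1/\eps$. By \eqref{energy} and the Cauchy--Schwarz inequality, a subsequence of $T_\eps$ converges to a locally integral current $T$ with
\[
\partial T=T_0\times\{0\},\qquad\spt T\cap\{t>0\}\subset\M,\qquad\|T\|(X\times\{t\})=0\ \text{ for all }t\ge0 .
\]
The currents $W_{\eps,t}=\pi_\#(T_\eps\res X\times[0,t])$ satisfy
\[
\mass(W_{\eps,t}-W_{\eps,s})\le\int_{X\times(s,t]}v_\eps\,d\mu_\eps\le A_\eps(t-s+\eps^2)^{1/2}.
\]
Since thin time slabs have uniformly small $\|T_\eps\|$-measure as $\eps\to0$, we get $W_{\eps,t_\eps}\to W_t=\pi_\#(T\res X\times[0,t])$ whenever $t_\eps\to t$. The slices of $T_\eps$ are $T_{\eps,t}=T_0-\partial W_{\eps,t}$. Therefore
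\begin{equation}\label{slices}
T_{\eps,t_\eps}\to T_t=T_0-\partial W_t,\qquad\mass(W_t-W_s)\le A_0|t-s|^{1/2}.
\end{equation}

{\it Step 3: time slices.} Let $P_{\eps,t}$ be $P_\eps$ translated by $-t/\eps$ in the $z$-direction and restricted to $U=X\times(-1,1)$. For $t>0$ and small $\eps$ it has no boundary in $U$, and by \eqref{energy} its mass is at most $3A_\eps$. Put $e_\eps(t)=\int v_\eps^2\,d\|P_{\eps,t}\|$. On each compact interval $I\subset(0,\infty)$, for small $\eps$,
\begin{equation}\label{cheb}
\int_I e_\eps\,dt\le2A_\eps .
\end{equation}
By Fatou's lemma, $\liminf e_\eps(t)<\infty$ for a.e. $t$. Fix such a $t$, at which the convergence of Step 1 also holds, and take any subsequence along which $e_\eps(t)$ is bounded.

Along this subsequence $\int(1-|\nabla z|^2)\,d\|P_{\eps,t}\|\to0$. By \eqref{BV}, the oscillation of $\nu_\eps^\phi$ on $(t-\eps,t+\eps)$ is $O(\eps)$. Since
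\[
\int\phi(x)\zeta(z)|\nabla z|^2\,d\|P_{\eps,t}\|=\int\zeta(z)\,\nu_\eps^\phi(t+\eps z)\,dz,
\]
we obtain $\|P_{\eps,t}\|\rightharpoonup\mu_t\times\LL^1$ in $U$.

Note that $z$ and the elements of $\A(X)$ belong to $\A(Y)$. By \eqref{FVeps} and Theorem \ref{allard}, $\mu_t\times\LL^1=\theta\HH^{k+1}\res S$ is integral, and $|\nabla z|=1$ on it. The coarea formula gives $\mu_t=\theta(\cdot,z)\HH^k\res S_z$ for a.e. $z$, where $S_z=\{x:(x,z)\in S\}$. So $\mu_t$ is $k$-integral. Product charts show that, for $\phi,\psi\in\A(X)$, the quantity $\ip\phi\psi$ is the same for $\mu_t$ and for $\mu_t\times\LL^1$.

A further subsequence of $P_{\eps,t}$ converges to a current compatible with $\mu_t\times\LL^1$. The slice of $P_{\eps,t}$ at height $z$ projects to $T_{\eps,t+\eps z}$. By \eqref{slices}, almost every slice of the limit projects to $T_t$. Since slices inherit multiplicities, $T_t$ is compatible with $\mu_t$.

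{\it Step 4: the inequalities.} Fix $\phi,\psi,\chi\in\A(X)$ and $\zeta\in C_c(-1,1)$ with $\int\zeta=1$. Consider the uniformly bounded functions
\[
\alpha_\eps(t)=\int\chi\zeta\ip\phi\psi\,d\|P_{\eps,t}\|,\qquad\alpha(t)=\int\chi\ip\phi\psi\,d\mu_t .
\]
By Step 3 and \eqref{varconv}, $|\alpha_\eps-\alpha|\,1_{\{e_\eps\le\Lambda\}}\to0$ a.e., for every $\Lambda$. With \eqref{cheb}, this gives $\alpha_\eps\to\alpha$ in $L^1_{\rm loc}(0,\infty)$. Integrating against continuous functions of $t$, we obtain
\[
\ip\phi\psi\,\mu_\eps\rightharpoonup\ip\phi\psi\,\mu_t\,dt .
\]
Now pass to the limit in \eqref{normaleps}, multiplied by $\mu_\eps$. Taking densities with respect to $\mu$ and optimizing over $\lambda$ gives \eqref{normal}. The limits of \eqref{radialeps} and \eqref{brakkeeps} give \eqref{radial} and the distributional form of \eqref{brakke}. By the latter, $\int\phi\,d\mu_t$ is locally of bounded variation, so we may choose $\mu_t$ weakly left continuous. Then \eqref{brakke} holds for all $0<t_1<t_2$.

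{\it Step 5: initial value and extinction.} We have $\mu_t\ge\|T_t\|$ for a.e. $t$, and hence for all $t>0$ by left continuity and \eqref{slices}. As $t\to0$, $T_t\to T_0$. So every limit of $\mu_t$ dominates $\|T_0\|$ and has mass at most $A_0$. Thus $\mu_t\rightharpoonup\mu_0:=\|T_0\|$, and \eqref{brakke} holds for $t_1=0$ as well. With \eqref{slices}, this proves (i).

For (ii), let $g$ be smooth, convex and zero exactly on $(-\infty,0]$, and put $w=f_p+kt-R^2/2$. Use \eqref{brakke} with $g(w)$ and \eqref{radial} with $g'(w)$:
\begin{equation}\label{barrier}
\int g(w)\,d\mu_t\le\int_0^t\!\!\int g'(w)(k+Hf_p)\,d\mu\le-\int_0^t\!\!\int g''(w)|\nabla f_p|^2\,d\mu\le0 .
\end{equation}
This is (ii). In particular, $T$ has compact support and is an integral current. \qed

\begin{remark}\label{smooth}
Suppose that an open set $U\subset X$ is a smooth Riemannian $n$-manifold. Then, in $U$, any flow as in Definition \ref{def} is a classical integral Brakke flow.

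Indeed, suitable functions $f_p$ are local coordinates, so $C_c^\infty(U)\subset\A$. Hence $H$ is a vector field on $U$, with $|H|\le v$. For nearby $p$, the Hessian of $f_p$ is the identity up to $O(d_p^2)$. So \eqref{radial} gives, for $V=\phi\,\mathrm{grad}f_p$ with $\phi\ge0$,
\[
\int\big(\mathrm{div}_{\mu_t}V+H\cdot V\big)\,d\mu\le C\int\phi\,d_p^2\,d\mu .
\]
On a ball of radius $cr$, with $c=c(n)$ small, the fields $\mathrm{grad}f_p$ positively span the tangent spaces when $p$ runs over the vertices of a concentric regular simplex of size $r$. By a partition of unity, every smooth compactly supported $V$ is thus a finite sum $\sum\phi_i\,\mathrm{grad}f_{p_i}$, with $\phi_i\ge0$, $\sum\phi_i\le C/r$ and $d_{p_i}\le Cr$ on $\spt\phi_i$. Letting $r\to0$ and replacing $V$ by $-V$ shows that $H$ is the generalized mean curvature. Then \eqref{brakke} implies Brakke's inequality.

Conversely, a compactly supported integral Brakke flow in a Hadamard manifold satisfies Definition \ref{def} with $v=|H|$, by Hessian comparison and Brakke's perpendicularity theorem \cite{Br}.
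\end{remark}

\section{Monotonicity of the Gaussian integral}

Consider any integral Brakke flow. Fix $(p,s)$, and for $t<s$ write $\tau=s-t$, $f=f_p$ and $\rho=\rho_{p,\tau}$. Put
\[
b_p=\big(d_p^2-|\nabla f|^2\big)^{1/2},\qquad Q_{p,s}=v^2+\frac{Hf}\tau+\frac{b_p^2}{4\tau^2}.
\]
Applying \eqref{normal} on small balls gives $|Hf|\le vb_p$. It follows that
\begin{equation}\label{Q}
\Big(v-\frac{b_p}{2\tau}\Big)^2\le Q_{p,s},\qquad\Big(Hf+\frac{b_p^2}{2\tau}\Big)^2\le b_p^2\,Q_{p,s}.
\end{equation}
Let $\psi\ge0$ be smooth and $\phi=\psi(f/\tau)\rho$. Then
\[
\partial_t\phi=\psi\rho\Big(\frac k{2\tau}-\frac f{2\tau^2}\Big)+\psi'\rho\frac f{\tau^2},\qquad\frac{\partial\phi}{\partial f}=\Big(\frac{\psi'}\tau-\frac\psi{2\tau}\Big)\rho .
\]
Use \eqref{brakke} with $\phi$. From its right side subtract the nonpositive quantity \eqref{radial}, taken with the test function $\phi/2\tau$. The terms containing $k$ cancel, and we obtain
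\begin{equation}\label{huisken}
\int\phi\,d\mu_{t_2}-\int\phi\,d\mu_{t_1}\le\int_{t_1}^{t_2}\!\!\int\Big[-\psi\,Q_{p,s}+\frac{\psi'}\tau\Big(Hf+\frac{b_p^2}{2\tau}\Big)\Big]\rho\,d\mu_tdt .
\end{equation}
We shall control Gaussian tails and moments through the identity
\begin{equation}\label{tail}
\rho_{p,a}=2^{k/2}e^{-d_p^2/8a}\rho_{p,2a}.
\end{equation}

\medskip
\noindent{\bf Proof of Theorem \ref{reg}, first part}: Monotonicity is \eqref{huisken} with $\psi=1$. Upper semi-continuity follows, because $\Theta(p,s)=\inf_{t<s}F(p,s-t,t)$ and $F$ is continuous in its first two variables. Clearly $\Theta=0$ outside $\M$.

Suppose that $\mu_t$ has density $\theta$ at $x$. For $t'<t$, monotonicity about $(x,t+a)$ gives $F(x,t+a-t',t')\ge F(x,a,t)$. Letting $a\to0$, we get
\begin{equation}\label{lower}
\Theta(x,t)\ge\theta .
\end{equation}
So $\Theta\ge1$ $\mu$-a.e., and by upper semi-continuity on all of $\M$.

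It remains to prove the reverse of \eqref{lower} almost everywhere. By \eqref{brakke}, the formula $\int\phi\,d\mathcal E=\int(\partial_t\phi+H\phi)\,d\mu$ defines a Radon measure $\mathcal E\ge v^2\mu$ on $X\times(0,\infty)$. For $0\le\phi\in\A$,
\[
\int\phi\,d\mu_{t-r^2}\le\int\phi\,d\mu_t+\int_{X\times[t-r^2,t]}\big(\phi\,d\mathcal E+|H\phi|\,d\mu\big).
\]
For all but countably many $t$ we have $\mathcal E(X\times\{t\})=0$. For such $t$, the $5r$-covering lemma shows that $\mathcal E(B_r(x)\times[t-r^2,t])=o(r^k)$ for $\HH^k$-a.e. $x$. Also $F(\cdot,\cdot,s)\le(4\pi s)^{-k/2}\mu_0(X)$ by monotonicity, so $\mu_s(B_r)\le Cr^k$ for $s\ge t/2$.

Take for $\phi$ the function $\rho_{x,r^2}$, cut off at distance $Rr$ from $x$. Then $\phi\le Cr^{-k}$ and $|H\phi|\le Cr^{-k-1}v$. By the Cauchy--Schwarz inequality, the last integral tends to $0$ as $r\to0$. Letting $R\to\infty$ and using \eqref{tail}, we obtain $\Theta(x,t)\le\theta$. \qed

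\section{Regularity at points of density close to one}

The definitions are invariant under parabolic scaling and translation in time. The theorem will follow from the next lemma.

\begin{lemma}\label{blowup}
Consider a sequence of integral Brakke flows in proper CAT(0)-spaces $X_j$, starting before time $-j^2$ and carrying currents $T^j$. Suppose that $(x_j,0)\in\M_j$ and
\begin{equation}\label{pinch}
F_j(p,a,t)\le1+1/j\qquad\text{for }p\in B_j(x_j),\ a\le j^2,\ |t|\le j^2 .
\end{equation}
Then, along a subsequence, \eqref{flat1} and \eqref{flat2} hold at $(x_j,0)$ with $r=1$ and $\eta=\eta_j\to0$.
\end{lemma}

\begin{proof}
Write $B_R=B_R(x_j)$. We omit the index $j$ from $\mu_t$, $F$, $v$ and $H$. If $(p,s)\in\M_j$ stays at bounded distance from $(x_j,0)$, then \eqref{huisken}, \eqref{pinch} and $\Theta\ge1$ give
\begin{equation}\label{Qsmall}
\int_{-7}^s\!\int Q_{p,s}\,\rho_{p,s-t}\,d\mu_tdt\le1/j .
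\end{equation}
By \eqref{tail} and \eqref{pinch}, $\int d_p^l\rho_{p,a}\,d\mu_t\le C_la^{l/2}$ for bounded $p,a,t$. Since $F(x_j,-t,t)\ge1$, there are also $c,C_0>0$ such that
\begin{equation}\label{somemass}
\mu_t(B_{C_0})\ge c\qquad(-7\le t\le-1).
\end{equation}

{\it Step 1: the velocity is small.} We claim that, for every $R$,
\begin{equation}\label{vsmall}
\int_{-6}^{-3}\!\int_{B_R}v^2\,d\mu_tdt\to0 .
\end{equation}
By \eqref{somemass}, there is $(y,s)=(y_j,s_j)\in\M_j$ with $y\in\overline B_{C_0}$ and $-2\le s\le-1$. Put $I_j(\tau)=F(y,\tau/2,s-\tau)$.

First fix $\tau\in(0,1)$. For $t\le-1$, \eqref{Q} gives $v\le Q_{x_j,0}^{1/2}+d_{x_j}$. Apply \eqref{brakke} to the time independent function $\rho_{y,\tau/2}$ on $[s-\tau,s-\tau/2]$:
\[
1\le F(y,\tau/2,s-\tau/2)\le I_j(\tau)+\int_{s-\tau}^{s-\tau/2}\!\!\int\frac{d_y}\tau\,\rho_{y,\tau/2}\big(Q_{x_j,0}^{1/2}+d_{x_j}\big)d\mu_tdt .
\]
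On this interval $\rho_{y,\tau/2}\le C(\tau)\rho_{x_j,-t}$, so the term with $Q$ tends to $0$ by \eqref{Qsmall}. The other term is at most $C\sqrt\tau$. Thus $\liminf_jI_j(\tau)\ge1-C\sqrt\tau$.

Next use \eqref{huisken} about $(y,s)$ with $\psi(u)=2^{k/2}e^{-u/2}$, for which $\phi=\rho_{y,\tau/2}$. By \eqref{Q} and \eqref{Qsmall}, for fixed $\tau_1>0$ we have $I_j(\tau_1)\le I_j(\tau_2)+o(1)$, uniformly in $\tau_2\in[\tau_1,5]$. Since $\tau_1$ may be taken arbitrarily small,
\begin{equation}\label{half}
I_j(\tau)\ge1-o(1)\qquad\text{uniformly for }1\le\tau\le5 .
\end{equation}

Finally, let $t\in[-6,-3]$ and $\tau=s-t\in[1,5]$. For a.e. $t$, \eqref{radial} with the test function $\rho_{y,a}/2a$ gives
\begin{align*}
\partial_aF(y,a,t)&=\int\rho_{y,a}\Big(\frac{d_y^2}{4a^2}-\frac k{2a}\Big)d\mu_t\\
&\ge\int\frac{\rho_{y,a}}{2a}\Big[\Big(Hf_y+\frac{b_y^2}{2\tau}\Big)+\Big(\frac1{2a}-\frac1{2\tau}\Big)b_y^2\Big]d\mu_t .
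\end{align*}
Integrate over $a\in[\tau/2,\tau]$ and then over $t$. The left side is at most $o(1)$, by \eqref{pinch} and \eqref{half}. The first term on the right tends to $0$ by \eqref{Q} and \eqref{Qsmall}, since $\rho_{y,a}\le2^{k/2}\rho_{y,\tau}$. Hence $\int_{-6}^{-3}\int_{B_R}b_y^2\,d\mu_tdt\to0$. As $v\le Q_{y,s}^{1/2}+b_y/2\tau$, this proves \eqref{vsmall}.

{\it Step 2: two flat time slices.} By \eqref{normal} and \eqref{radial}, for a.e. $t$ the measure $\mu_t$ has first variation bounded by $v\mu_t$. Here it suffices to consider countably many centers and test functions, by \eqref{quad}. By \eqref{vsmall}, we can choose $R_j\to\infty$ slowly, and such times $t_j\in(-6,-5)$ and $t_j'\in(-4,-3)$, with
\[
R_j\int_{B_{10R_j}}v\,d\mu_t\to0\qquad\text{for }t=t_j,\ t'_j .
\]
We may also require that $\mu_t$ be integral and compatible with $T^j_t$ at these two times.

Let $G_j$ be the set of points of $B_{R_j}$ that are $(1/R_j,R_j)$-good for $\mu_{t_j}$ and have density at least $1$. By \eqref{maximal}, $\mu_{t_j}(B_{R_j}\setminus G_j)\to0$. By \eqref{pinch}, $\mu_{t_j}(B_{6R_j})\le CR_j^k$. So Lemma \ref{density} gives
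\[
\mu_{t_j}(B_r(p))\ge(\omega_k-Cr/R_j)\,r^k\qquad(p\in G_j,\ r\le R_j).
\]
On the other hand, $F(p,1,t_j)\le1+1/j$. This quantity is an integral of the increasing function $r\mapsto\mu_{t_j}(B_r(p))$ against a positive weight, and the function $\omega_kr^k$ gives the value $1$. By Fatou's lemma, $\mu_{t_j}(B_r(p))\to\omega_kr^k$ for each $r$, uniformly in $p\in G_j$.

By \eqref{somemass}, $G_j$ meets $B_{C_0}$. Thus Lemma \ref{flat} applies, with $\theta=1$ and a base point in $G_j\cap B_{C_0}$. So $G_j$ subconverges to $\R^k$ with Lebesgue measure. The same holds for the corresponding set $G_j'$ at time $t'_j$.

{\it Step 3: the flow stays near these slices.} Let $(q_j,u_j)\in\M_j$, with $q_j\in B_R$ and $-4\le u_j\le2$. We claim that $\dist(q_j,G_j)\to0$.

Suppose instead that the distance is at least $\beta>0$ along a subsequence. We may assume that $d_{q_j}^2|_{G_j}$ converges to a continuous function $w\ge\beta^2$ on $\R^k$. In a CAT(0)-space, approximate midpoints are close to midpoints. Hence the CAT(0) inequality for $d^2_{q_j}$ passes to the limit, and $w(y)-|y|^2$ is convex. If $y_0$ minimizes $w$, then $w(y)\ge\beta^2+|y-y_0|^2$. Since $1\le u_j-t_j\le8$, this and \eqref{tail} give
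\[
1\le\limsup_jF(q_j,u_j-t_j,t_j)\le e^{-\beta^2/32},
\]
a contradiction.

By \eqref{lower}, $G'_j\times\{t'_j\}\subset\M_j$. So on bounded sets $G'_j$ lies within $o(1)$ of $G_j$. In the limit this defines an isometric embedding $\R^k\to\R^k$, which must be onto. Hence, on bounded sets, $G_j$ also lies within $o(1)$ of $G_j'$. Therefore
\begin{equation}\label{confine}
\sup\big\{\dist(q,G_j'):(q,u)\in\M_j,\ q\in B_R,\ -4\le u\le2\big\}\to0 .
\end{equation}
In particular we may add $x_j$ to $G_j'$ and use it as base point. Let $h_j$ be the maps that Lemma \ref{flat} provides for $\mu_{t'_j}$. By \eqref{confine} and Lemma \ref{flat}(i), their distortion on $B_4\cap\bigcup_{-4\le u\le2}M_u$ tends to $0$. This proves \eqref{flat1}.

{\it Step 4: there are no holes.} Let $\chi_j$ be as in Lemma \ref{constancy}, and consider the current $(h_j\times\mathrm{id})_\#(T^j\res\chi_j)$ in $\R^k\times\R$. By Step 3, for large $j$ no point of $\M_j\cap\{2\le d_{x_j}\le3\}$ is mapped into $\Omega=\B\times(-4,2)$. So this current has no boundary in $\Omega$, and it is given there by a constant $c_j$.

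Slicing at $t'_j$, we see that $(h_j)_\#(T^j_{t_j'}\res\chi_j)$ is given in $\B$ by the constant $\pm c_j$. By Lemma \ref{constancy} with $\theta=1$, these constants subconverge to an odd integer. Hence $c_j\ne0$ for large $j$. It follows that $\Omega$ lies in the image of $\spt T^j\cap\{d_{x_j}\le3\}$, and so in the image of $\M_j\cap\{d_{x_j}<2\}$. This proves \eqref{flat2}.
\end{proof}

\noindent{\bf Proof of Theorem \ref{reg}, second part}: Arguing by contradiction with Lemma \ref{blowup}, we find $j=j(k,\eta)$ such that \eqref{pinch} implies \eqref{flat1} and \eqref{flat2} with $r=1$. Put $\delta=1/j$. If $\Theta(x_0,t_0)<1+\delta$, choose $0<t_1<t_0$ with $F(x_0,t_0-t_1,t_1)<1+\delta$. By monotonicity and continuity, there is $R>0$ such that
\[
F(p,a,t)\le F(p,a+t-t_1,t_1)<1+\delta\qquad\text{for }p\in B_R(x_0),\ a\le R^2,\ |t-t_0|\le R^2 .
\]
Take $r_0=R/2j$. After rescaling by $r\le r_0$ about $(x,t)$, this gives \eqref{pinch}. Hence \eqref{flat1} and \eqref{flat2} hold.

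In particular, the Gromov--Hausdorff distance between $M_t\cap B_r(x)$ and $B_r(0)\subset\R^k$ is at most $C\eta r$ for all these $x,t,r$. The Reifenberg theorem of Cheeger and Colding \cite[Appendix 1]{CC}, see also \cite{GV}, states that a complete metric space satisfying such an estimate at all points of a ball and all small scales, with $\eta\le\eta(k,\alpha)$, is $\alpha$-bi-H\"older homeomorphic near the center of that ball to an open subset of $\R^k$. This completes the proof. \qed

\section{Compact spaces with curvature bounded above}

Let $X$ be the Euclidean cone over $\Sigma$, with vertex $o$. The metric induced on the unit sphere is bi-Lipschitz and infinitesimally equal to $d_\Sigma$, so both metrics have the same currents, masses and gradients. For $p\in\Sigma$, the function $\ell_p$ extends to $X$ as $f_o-f_p+\frac12$.

\medskip
\noindent{\bf Proof of Theorem \ref{long}}: Apply the construction of Section 3 to $T_0$ in $X$. For $p=o$, the deformation in Lemma \ref{var} is defined for both signs of $s\zeta$, and \eqref{comparison} is an identity. Hence \eqref{radial} holds with equality for $p=o$, for test functions of either sign. So \eqref{barrier} remains valid with $g(w)=w^2$ and $w=f_o+kt-\frac12$. It shows that $\mu_t$ lies on the sphere of radius $r=\sqrt{1-2kt}$. This defines $\hat\mu_s$. It also gives $\nabla f_o=0$, and then $Hf_o=-k$ by the equality in \eqref{radial}.

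Dilate each time slice by $1/r$. We obtain $\hat\mu_s$, together with $\hat v=rv$ and a derivation $\hat H$. For a.e. $s$ these satisfy \eqref{normal} and \eqref{radial} at fixed time, and $\hat Hf_o=-k$. About the point $(o,1/2k)$ we have $Q=v^2-k^2/r^2\ge0$, and $F$ is a constant multiple of $\hat\mu_s(\Sigma)$. Since $ds=dt/r^2$, \eqref{huisken} shows that $\hat\mu_s(\Sigma)$ is non-increasing and that
\[
\int_0^\infty\!\!\int(\hat v^2-k^2)\,d\hat\mu_sds\le\mass(T_0).
\]

Fix $p\in\Sigma$. The map that sends $x\in X$ to the point of $\R^2$ with polar coordinates $d_o(x)$ and $\angle_o(p,x)\in[0,\pi]$ is $1$-Lipschitz. It follows that, at a point of $\Sigma$, the function $\ell_p+\lambda f_o$ has local Lipschitz constant at most $(1+(\ell_p+\lambda)^2)^{1/2}$. By \eqref{normal}, with $\lambda'=\ell_p+\lambda$,
\[
(\hat H\ell_p+k\ell_p-\lambda'k)^2\le\hat v^2(1+\lambda'^2)\qquad\text{for all }\lambda'\in\R .
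\]
Hence $(\hat H\ell_p+k\ell_p)^2\le\hat v^2-k^2$. Since $k+\hat Hf_p=-\hat H\ell_p$ and $\nabla f_p=-\nabla\ell_p$, \eqref{radial} yields
\begin{equation}\label{almoststat}
\int\big(k\phi\,\ell_p-\ip\phi{\ell_p}\big)\,d\hat\mu_s\le\int\phi\sqrt{\hat v^2-k^2}\,d\hat\mu_s .
\end{equation}
By separability, for a.e. $s$ this holds for all $p\in\Sigma$ and all $0\le\phi\in\A$.

For a.e. $s$, the radial projection $\hat T_s$ of $T_t$ is an integral cycle compatible with $\hat\mu_s$. Moreover, $T_0-\hat T_s$ bounds the radial projection of $W_t$, which is supported away from $o$. Choose such times $s_j\to\infty$ with $\int(\hat v^2-k^2)\,d\hat\mu_{s_j}\to0$.

The measures $\hat\mu_{s_j}$ have first variation in $X$ bounded by $\hat v\hat\mu_{s_j}$, so Theorem \ref{allard} applies. Along a subsequence, $\hat\mu_{s_j}$ converges to a $k$-integral measure $\mu_\infty$, and $\hat T_{s_j}$ converges to a cycle $T_\infty$ compatible with it. By \eqref{varconv}, the limit of \eqref{almoststat} is \eqref{stationary}.

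Finally, Wenger \cite[Theorem 1.4]{We07} proved that in a complete geodesic CAT(1)-space, weak convergence of integral cycles with bounded mass implies that the filling volume of the difference tends to $0$. So $T_\infty$ is homologous to $\hat T_{s_j}$ for large $j$, and hence to $T_0$. \qed

\begin{thebibliography}{99}

\bibitem{ACDN} M. Agnoletto, J. C. Correa Hoyos, M. F. da Silva, S. Nardulli, {\it Allard's interior $\varepsilon$-regularity theorem in Alexandrov spaces}, arXiv:2504.10758.

\bibitem{Al72} W. K. Allard, {\it On the first variation of a varifold}, Ann. of Math. 95 (1972), 417--491.

\bibitem{Al86} W. K. Allard, {\it An integrality theorem and a regularity theorem for surfaces whose first variation with respect to a parametric elliptic integrand is controlled}, Proc. Sympos. Pure Math. 44 (1986), 1--28.

\bibitem{AK1} L. Ambrosio, B. Kirchheim, {\it Currents in metric spaces}, Acta Math. 185 (2000), 1--80.

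\bibitem{AK2} L. Ambrosio, B. Kirchheim, {\it Rectifiable sets in metric and Banach spaces}, Math. Ann. 318 (2000), 527--555.

\bibitem{Br} K. Brakke, {\it The motion of a surface by its mean curvature}, Princeton Univ. Press, 1978.

\bibitem{BH} M. Bridson, A. Haefliger, {\it Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{CC} J. Cheeger, T. Colding, {\it On the structure of spaces with Ricci curvature bounded below. I}, J. Differential Geom. 46 (1997), 406--480.

\bibitem{DDG} G. De Philippis, A. De Rosa, F. Ghiraldin, {\it Rectifiability of varifolds with locally bounded first variation with respect to anisotropic surface energies}, Comm. Pure Appl. Math. 71 (2018), 1123--1148.

\bibitem{ES} J. Eells, J. H. Sampson, {\it Harmonic mappings of Riemannian manifolds}, Amer. J. Math. 86 (1964), 109--160.

\bibitem{GV} N. Gigli, I. Y. Violo, {\it Notes on the Cheeger and Colding version of the Reifenberg theorem for metric spaces}, arXiv:2406.13771.

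\bibitem{GS} M. Gromov, R. Schoen, {\it Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one}, Publ. Math. IH\'ES 76 (1992), 165--246.

\bibitem{HZZ} B.-X. Han, H.-C. Zhang, X.-P. Zhu, {\it Lipschitz regularity of harmonic map heat flows from RCD spaces into CAT(0) spaces}, arXiv:2608.03442.

\bibitem{HKST} J. Heinonen, P. Koskela, N. Shanmugalingam, J. Tyson, {\it Sobolev spaces on metric measure spaces}, Cambridge Univ. Press, 2015.

\bibitem{Hu} G. Huisken, {\it Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. 31 (1990), 285--299.

\bibitem{Il} T. Ilmanen, {\it Elliptic regularization and partial regularity for motion by mean curvature}, Mem. Amer. Math. Soc. 108 (1994), no. 520.

\bibitem{Ki} B. Kirchheim, {\it Rectifiable metric spaces: local structure and regularity of the Hausdorff measure}, Proc. Amer. Math. Soc. 121 (1994), 113--123.

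\bibitem{KS} N. Korevaar, R. Schoen, {\it Sobolev spaces and harmonic maps for metric space targets}, Comm. Anal. Geom. 1 (1993), 561--659.

\bibitem{La} U. Lang, {\it Local currents in metric spaces}, J. Geom. Anal. 21 (2011), 683--742.

\bibitem{LSSW} F.-H. Lin, A. Segatti, Y. Sire, C. Wang, {\it Heat flow of harmonic maps into CAT(0)-spaces}, arXiv:2601.18046.

\bibitem{LW} F.-H. Lin, C. Wang, {\it Remarks on the heat flow of harmonic maps into CAT(0)-spaces}, arXiv:2603.10411.

\bibitem{Li} L. Lin, {\it Closed geodesics in Alexandrov spaces of curvature bounded from above}, arXiv:0909.4981.

\bibitem{Ly} A. Lytchak, {\it Euclidean filling inequalities in CAT(0) spaces}, arXiv:2611.13159.

\bibitem{Ma} U. Mayer, {\it Gradient flows on nonpositively curved metric spaces and harmonic maps}, Comm. Anal. Geom. 6 (1998), 199--253.

\bibitem{OAI} OpenAI, {\it Sharp integral fillings in CAT(0) spaces}, preprint (2026), github.com/openai/math.

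\bibitem{Pr} D. Preiss, {\it Geometry of measures in $\R^n$: distribution, rectifiability, and densities}, Ann. of Math. 125 (1987), 537--643.

\bibitem{St} S. Stadler, {\it The structure of minimal surfaces in CAT(0) spaces}, arXiv:1808.06410.

\bibitem{We05} S. Wenger, {\it Isoperimetric inequalities of Euclidean type in metric spaces}, Geom. Funct. Anal. 15 (2005), 534--554.

\bibitem{We07} S. Wenger, {\it Flat convergence for integral currents in metric spaces}, Calc. Var. Partial Differential Equations 28 (2007), 139--160.

\bibitem{Wh05} B. White, {\it A local regularity theorem for mean curvature flow}, Ann. of Math. 161 (2005), 1487--1519.

\bibitem{Wh09} B. White, {\it Currents and flat chains associated to varifolds, with an application to mean curvature flow}, Duke Math. J. 148 (2009), 41--62.

\bibitem{ZZ} H.-C. Zhang, X.-P. Zhu, {\it Lipschitz regularity of harmonic map heat flows into CAT(0) spaces}, arXiv:2601.20579.

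\end{thebibliography}
\end{document}
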